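\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\HH}{\mathcal H}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[Isometries of the scl norm of free groups]{On isometries of the stable commutator length norm of free groups and their rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the symmetry group of the stable commutator length norm of a non-abelian free group of finite rank. Every surjective linear isometry $B_1^H(F_n)\to B_1^H(F_m)$ is induced, up to sign, by an isomorphism $F_n\to F_m$. Thus the norm determines the rank, and its isometry group is $\{\pm1\}\times\Out(F_n)$. The same conclusion holds for the span of the counting quasimorphisms with the defect norm. More generally, a defect-preserving symmetry of the space of quasimorphisms which sends one non-trivial counting quasimorphism to another acts on all counting quasimorphisms as an automorphism, up to sign.
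\end{abstract}

\maketitle

\section{Introduction}

A group $G$ gives rise to two spaces in duality. One is the space $\HH_0(G)$ of homogeneous quasimorphisms modulo homomorphisms, normed by the defect $D$. The other is the space $B(G)=B_1^H(G)$ of null-homologous real combinations of conjugacy classes, modulo the relations $g^n=ng$, equipped with stable commutator length \cite{Bavard,scl}. For a free group $F$ the latter is a normed space whose finite-dimensional rational slices are rational polyhedra \cite{Rational}. The group $\Out(F)$ acts isometrically on both spaces.

Two lines of work suggest that there might be many further symmetries. Hartnick and Schweitzer \cite{HS} extended the action of $\Out(F)$ on quasimorphisms to an uncountable group ${\rm QOut}(F)$ of hidden symmetries, under which the orbit of the homomorphisms spans a dense subspace. Calegari and Walker \cite{CW} showed that a random homomorphism between free groups, of any ranks, preserves $\scl$, and Marchand \cite{Marchand} proved the same for inclusions of $\pi_1$-injective subsurfaces. In particular the spaces $B(F_n)$, $n\geq2$, all embed isometrically into each other. To our knowledge it was not known whether they are isometric, nor what their isometry groups are. Our main result answers both questions.

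\begin{theorem}\label{Main}
Let $F,F'$ be free groups of finite rank at least two, and let $T:B(F)\to B(F')$ be a linear bijection preserving $\scl$. Then $T=\varepsilon\rho_*$ for a sign $\varepsilon$ and an isomorphism $\rho:F\to F'$. The sign and the outer class of $\rho$ are unique. In particular, $B(F_n)$ and $B(F_m)$ are isometric only if $n=m$, and
\[{\rm Isom}(B(F),\scl)=\{\pm1\}\times\Out(F).\]
\end{theorem}

This is an analogue of Royden's theorem on the isometries of Teichm\"uller space \cite{Royden}. We do not assume that $T$ respects conjugacy classes, or even rational chains. Both have to be recovered from the norm.

We will deduce Theorem \ref{Main} from a statement about quasimorphisms. Write $\HH_0^*(F)\subset\HH_0(F)$ for the span of the counting quasimorphisms of Brooks \cite{Brooks}, and call its elements \emph{counting classes}. This subspace is invariant under $\Out(F)$ by \cite{HS}. Every class $\varphi\in\HH_0(F)$ is represented by a canonical measurable cocycle $c_\varphi$ on triples of boundary points.

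\begin{definition}
A class $\varphi$ is \emph{tame} if $c_\varphi$ has a representative which is continuous at almost every triple.
\end{definition}

Counting classes and their norm limits are tame. It turns out that one tame class is enough to pin down an isometry.

\begin{theorem}\label{Dual}
Let $V\subset\HH_0(F)$ and $V'\subset\HH_0(F')$ be subspaces containing the counting classes, and let $U:V'\to V$ be a linear bijection preserving the defect. Suppose that there is a non-zero tame class $\psi_0\in V'$ such that $U\psi_0$ is tame. Then there are a sign $\varepsilon$ and an isomorphism $\rho:F\to F'$ such that
\[U\psi=\varepsilon\rho^*\psi\qquad\text{for all }\psi\in\HH_0^*(F').\]
The sign and the outer class of $\rho$ are unique.
\end{theorem}

No continuity for pointwise convergence is required. Taking for $V$ the space $\HH_0^*(F)$, its norm closure, or all of $\HH_0(F)$, we obtain:

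\begin{corollary}
\begin{itemize}
\item[(i)] The normed space $(\HH_0^*(F),D)$ determines $F$, and its isometry group is $\{\pm1\}\times\Out(F)$. The same holds for its completion.
\item[(ii)] An element of ${\rm QOut}(F)$ which preserves the defect and sends some non-zero counting class to a counting class acts on $\HH_0^*(F)$ as an element of $\{\pm1\}\times\Out(F)$.
\end{itemize}
\end{corollary}

The proof has three steps, and the article is arranged accordingly. Section \ref{SecPrelim} fixes notation and constructs counting classes whose cocycles peak on prescribed sets of triangles. In Section \ref{SecFlat} we show that a quasimorphism dual to a top-dimensional face of the $\scl$ ball is computed by a finite automaton, and is therefore tame. This produces the class $\psi_0$. In Section \ref{SecProp} we show that tameness spreads from $U\psi_0$ to the images of all counting classes. In Section \ref{SecRec} we deduce that $U$ permutes generic ideal triangles and preserves tetrahedra, and we reconstruct $\rho$ from this. Section \ref{SecComp} compares the results with related work and states what remains open.

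\section{Preliminaries on quasimorphisms and boundary cocycles}\label{SecPrelim}

Throughout, $F$ and $F'$ are free groups of finite rank at least two with fixed bases. The letters $a,b$ denote two distinct basis elements of the group under consideration.

\subsection{Norms}
We use the following results. Surfaces are compact and oriented, and map to a rose with fundamental group $F$.

\begin{itemize}
\item[(S1)] (Bavard duality \cite{Bavard}, \cite[Section 2.6]{scl}.) The dual of $(B(F),\scl)$ is $(\HH_0(F),2D)$. If $S$ has no disc or sphere components, then $\varphi(\partial S)\le -D(\varphi)\chi(S)$ for every homogeneous quasimorphism $\varphi$.
\item[(S2)] (Calegari \cite{Rational}.) Every rational chain $c\in B(F)$ has an extremal surface: a surface $S$ whose boundary covers the curves of $c$ positively, with $\partial S=nc$ and $-\chi(S)=2n\scl(c)$ for some $n\geq1$.
\item[(S3)] (Calegari \cite{Faces}.) If $\Sigma$ is a surface with $\pi_1\Sigma=F$, then $\partial\Sigma$ lies projectively in the interior of a codimension one face of the unit ball of $B(F)$. This face is dual to the rotation quasimorphism of a hyperbolic structure on $\Sigma$.
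\end{itemize}

We put $\|\varphi\|=D(\varphi)/2$ and identify $\HH_0(F)$ with $H^2_b(F;\R)$.

\begin{lemma}
The norm $\|\varphi\|$ is the Gromov norm of $[\delta\varphi]$.
\end{lemma}

\begin{proof}
The Gromov norm is at least $D(\varphi)/2$ by \cite[Lemma 2.58]{scl}. Since the bounded $2$-coboundaries form a closed subspace \cite{MM}, it equals the supremum of $\langle\delta\varphi,z\rangle$ over $\ell^1$-cycles $z$ of norm at most one. Approximate $z$ by finite rational chains $z'$. Gluing the triangles of a multiple of $z'$ along cancelling edges gives $\scl(\partial z')\le\frac14\|z'\|_1+\frac12\|\partial z'\|_1$. By (S1) we get $\langle\delta\varphi,z\rangle\le D(\varphi)/2$ in the limit.
\end{proof}

\subsection{Boundary cocycles}
Let $\partial F$ be the boundary of the Cayley tree, with the uniform measure $\nu$. A \emph{cone} is the set of ends beyond an oriented edge. A \emph{triple} $(x,y,z)$ consists of three distinct ends. It has a median, three \emph{legs}, which we read away from the median, and three oriented \emph{sides} $xy$, $yz$, $zx$. A \emph{triangle} is a triple up to translation by $F$ and cyclic permutation. Triangles form a compact metrizable space.

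By Burger and Monod \cite{BM}, every class $\varphi$ corresponds to a unique alternating $F$-invariant $c_\varphi\in L^\infty((\partial F)^3)$ satisfying
\begin{equation}\label{Cocycle}
c_\varphi(x,y,z)=c_\varphi(w,y,z)+c_\varphi(x,w,z)+c_\varphi(x,y,w).
\end{equation}
The correspondence is linear and $\|c_\varphi\|_\infty=\|\varphi\|$. Its inverse is given by integration against $g_0\nu\otimes g_1\nu\otimes g_2\nu$.

\begin{lemma}\label{Limit}
Let $\psi$ be an antisymmetric function at bounded distance from $\varphi$. If $\psi(g^{-1}h)+\psi(h^{-1}k)+\psi(k^{-1}g)$ converges as $(g,h,k)$ tends to $(x,y,z)$ along rays, for almost every triple, then the limit is $c_\varphi$.
\end{lemma}

\begin{proof}
Let $g_n$ be the $n$-th vertex of the ray from $g$ to a $g\nu$-random end. The invariant cochains
\[\beta_n(g,h)=\mathbb E\big[\psi(g_n^{-1}g)+\psi(g^{-1}h)+\psi(h^{-1}h_n)-\psi(g_n^{-1}h_n)\big]\]
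are uniformly bounded, and $\delta\beta_n(g,h,k)=\delta\psi(g,h,k)-\mathbb E\,\delta\psi(g_n,h_n,k_n)$. A pointwise limit of a subsequence shows that the integrated limit is boundedly cohomologous to $\delta\psi$.
\end{proof}

For a reduced word $W$ let $C_W$ be the class of the function counting occurrences of $W$ minus occurrences of $W^{-1}$. By the lemma, its cocycle is the signed number of such occurrences on the three sides which contain the median in their interior. Counting cocycles are therefore locally constant, and we regard them as defined everywhere.

An end is \emph{regular} if it contains every reduced word, and a triple is regular if its vertices are. Regular ends have trivial stabilizers, and they form a comeagre set of full measure.

\subsection{Peak classes}
Let $k\ge2$. A \emph{$k$-block} is a reduced word $a^{\pm k}va^{\pm k}$, with independent signs, in which $v$ is non-empty, neither begins nor ends with $a^{\pm1}$, and does not contain $a^{\pm k}$. It is \emph{outward} if it has the form $a^{-k}va^k$. The inverse of an outward block is outward. Distinct occurrences of outward $k$-blocks on an oriented geodesic have no edge in common.

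\begin{definition}
A \emph{peak tripod} with parameters $k<\ell$ is a triple $A=(X,Y,Z)$ of reduced words of length $\ell$, with distinct initial letters, whose sides $X^{-1}Y$, $Y^{-1}Z$, $Z^{-1}X$ are outward $k$-blocks. Its \emph{peak class} is
\[\theta_A=\tfrac13\,(C_{X^{-1}Y}+C_{Y^{-1}Z}+C_{Z^{-1}X}).\]
Peak tripods are \emph{independent} if they have the same parameters and all their legs are distinct words.
\end{definition}

We also write $A$ for the set of triples beginning with $X,Y,Z$, and $\widehat A$ for the set of its translates and their cyclic permutations. Any finitely many non-empty open sets of triples contain translates of independent peak tripods. To see this, prolong the legs to distinct words of equal length ending in $b^{\pm1}$, and append a high power of $a$.

\begin{lemma}\label{Peak}
Let $A_1,\dots,A_r$ be independent peak tripods, $\theta_i=\theta_{A_i}$ and $\theta=\sum\theta_i$. Then $c_{\theta_i}=\delta_{ij}$ on $A_j$, and $\|\sum v_i\theta_i\|=\max|v_i|$ for all $v_i\in\R$. Outside $\bigcup\widehat A_i$ we have $c_\theta\le2/3$.
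\end{lemma}

\begin{proof}
Each side of a triple carries at most one outward block with the median in its interior. This gives the first two claims. If $c_\theta(x,y,z)>2/3$, then each of the three sides carries such a block, and each of these blocks is a side of some $A_i$.

Two of these blocks which both extend at least $k$ edges along a common leg end at the same point of it. Suppose that one block extends less than $k$ edges along one of its legs. Then its other leg begins with $a^{-1}$, so both blocks on that leg extend at least $k$ edges along it. They therefore share $2\ell-k>\ell$ edges or more. Since the legs of the $A_i$ are distinct words, the two blocks are mutually inverse. This is impossible for two sides of independent tripods.

Hence the blocks end at common points on all three legs. Each has length $2\ell$, so these points are at distance $\ell$ from the median. It follows that $(x,y,z)$ lies in some $\widehat A_i$.
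\end{proof}

The next inequality is our only means of transporting information along an isometry.

\begin{lemma}\label{Pin}
In the situation of Lemma \ref{Peak}, let $\|v\|\le1$ and $|v_i|\le 1$, and suppose that $|c_v-v_i|\le\eta$ almost everywhere on $A_i$. Let $U$ be a linear isometry, with values in $\HH_0$ of a free group, which is defined on $v$ and on the $\theta_i$. Put $a_i=c_{U\theta_i}$. Then almost everywhere
\[\Big|c_{Uv}-\sum v_ia_i\Big|\le6\Big(1-\sum a_i\Big)+\eta.\]
\end{lemma}

\begin{proof}
The class $v^0=v-\sum v_i\theta_i$ has norm at most $2$. Its cocycle is at most $\eta$ in absolute value on the $\widehat A_i$ and their reverses. Elsewhere $|c_\theta|\le2/3$. Thus $\|\theta\pm v^0/6\|\le1+\eta/6$. Now apply $U$.
\end{proof}

Reversing a tripod $A_j$ changes the signs of $\theta_j$ and $v_j$. So the inequality also holds with $-a_j$ in place of $a_j$ on the right-hand side.

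\section{Flat points of the scl norm}\label{SecFlat}

Call a non-zero $c\in B(F)$ \emph{flat} if $t\mapsto\scl(c+ty)$ is affine near $0$ for every $y\in B(F)$. The goal of this section is the following result.

\begin{proposition}\label{Flat}
Let $c$ be flat, and let $\varphi$ be a homogeneous quasimorphism with $D(\varphi)=1$ and $\varphi(c)=2\scl(c)$. Then $\varphi$ is tame.
\end{proposition}

The convex cone $\mathcal K=\{y:\varphi(y)=2\scl(y)\}$ contains $c$ in its algebraic interior. So do all nearby chains supported on the same conjugacy classes. We may therefore assume that $c$ is a positive integral combination of cyclically reduced words $w_1,\dots,w_p$.

\subsection{The automaton}
Call a surface $S$ \emph{tight} if each component has boundary, each boundary curve covers some $w_i$ positively, and $\varphi(\partial S)=-\chi(S)$. Finite covers and disjoint unions of tight surfaces are tight.

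As in \cite{Rational}, a tight surface can be homotoped to a union of \emph{rectangles} and \emph{polygons}. A rectangle pairs a letter of some $w_i$ with an inverse letter of some $w_j$. The polygons are the complementary regions, and they map to the base point. They are discs, since a compression would contradict (S1). The \emph{type} of a directed rectangle is the ordered pair of positions in the $w_i$ on its left and on its right. There are finitely many types.

Let $\Gamma$ be the directed graph whose vertices are the types. It has an edge $q\to q'$ if some polygon in a tight surface can be entered along a rectangle of type $q$ and left, through a different side, along a rectangle of type $q'$. Label this edge by the letter read along $q'$. The label of a path is an element of $F$, and we write $\varphi(\gamma)$ for the value of $\varphi$ on the label of $\gamma$.

\begin{lemma}\label{Add}
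If $\gamma_1,\gamma_2$ are closed paths at the same vertex $q$, then $\varphi(\gamma_1\gamma_2)=\varphi(\gamma_1)+\varphi(\gamma_2)$.
\end{lemma}

\begin{proof}
For each edge of $\gamma=\gamma_1\gamma_2$ take a separate tight surface containing the corresponding polygon. After passing to covers, no rectangle meets a polygon twice. Cut the relevant rectangles across and reglue them so that the chosen polygons follow one another. This preserves the Euler characteristic and the boundary chain. We obtain a tight surface $S$ in which $\gamma$ is a simple closed curve, running lengthwise through distinct rectangles.

Cut $S$ along $\gamma$. On the left of the cut, the two rectangles of type $q$ provide two arcs from $\gamma$ to corresponding points of $\partial S$. Cut along these arcs and reglue crosswise. The new surface has Euler characteristic $\chi(S)$ and boundary $\partial S\pm(\gamma_1+\gamma_2-\gamma)$. It has no disc components, because every component has a boundary curve covering some $w_i$. By (S1) and tightness,
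\[\pm(\varphi(\gamma_1)+\varphi(\gamma_2)-\varphi(\gamma))\le0.\]
Performing the operation on the right of the cut gives the opposite sign.
\end{proof}

\begin{lemma}\label{All}
There is a strongly connected component $\Gamma_0$ of $\Gamma$ in which every element of $F$ is the label of a path.
\end{lemma}

\begin{proof}
Given a reduced word $w$, choose a cyclically reduced $g\in[F,F]$ which contains $w$ and has no power conjugate to a power of any $w_i$. For small rational $t>0$ both $c+tg$ and $c+tg^{-1}$ lie in $\mathcal K$. Take extremal surfaces for them. After passing to finite covers, their boundary curves over $g$ and $g^{-1}$ have equal degrees and can be glued in pairs. A closed component of the result would have negative Euler characteristic, and deleting it would contradict (S1). So the result is tight.

It contains a curve representing a power of $g$. This curve is homotopic to a closed non-backtracking path through rectangles and polygons, which gives a closed path in $\Gamma$. A lift of this path to the tree traverses the axis of $g$, so a subpath of one of its powers has label $w$.

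Thus every $w$ is a label in some strongly connected component. If $w$ is a label in a component, so is every subword of $w$. If each component missed some word, a reduced word containing all these words would give a contradiction.
\end{proof}

There are real weights on the edges of $\Gamma_0$ such that $\varphi(\gamma)$ is the total weight of $\gamma$ for every closed path. Indeed, choose paths $\alpha_q$ from a base vertex to $q$ and $\beta_q$ back. Give an edge $e:q\to q'$ the weight $\varphi(\alpha_qe\beta_{q'})-\varphi(\alpha_q\beta_q)$. Lemma \ref{Add} and conjugation invariance show that these weights have the required property.

\subsection{Additivity}
The following argument uses the minimal ideal of a transition semigroup, a standard device in automata theory.

\begin{lemma}\label{Blocks}
There is a reduced word $u$, beginning and ending with $a$, such that
\[\varphi(P_1\cdots P_m)=\varphi(P_1)+\dots+\varphi(P_m)\]
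for all reduced words $P_i$ of the form $up_iu$.
\end{lemma}

\begin{proof}
Let $R_w$ be the relation consisting of the pairs $(q,q')$ joined by a path in $\Gamma_0$ with label $w$. It is non-empty by Lemma \ref{All}. If $ww'$ is reduced then $R_{ww'}=R_wR_{w'}$, since every path from $1$ to $ww'$ in the tree passes through $w$.

The relations $R_w$ with $w$ beginning and ending in $a$ form a finite semigroup $\Sigma$. Choose $u$ such that $e=R_u$ is an idempotent in the minimal ideal of $\Sigma$. Then $e\Sigma e$ is a group with identity $e$, and it contains $R_P$ whenever $P=upu$ is reduced.

Since $e$ is non-empty and idempotent, there are vertices $q$ with $(q,q)\in e$. Call two such vertices equivalent if $e$ relates them in both directions, and let $Q$ be a set of representatives. Let $g\in e\Sigma e$ have group inverse $h$. For $q\in Q$ we have $(q,q)\in gh$, so there is $r$ with $(q,r)\in g$ and $(r,q)\in h$. Then $(r,r)\in hg=e$, and we may replace $r$ by its representative in $Q$. If $q_1,q_2$ lead to the same $r$, then they are equivalent. Thus $g$ contains the graph of a permutation of $Q$.

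For each $P=upu$ choose such a permutation $\pi_P$, together with paths labelled $P$ from $q$ to $\pi_P(q)$ for all $q\in Q$. Let $\sigma(P)$ be the mean weight of these paths. The paths chosen for $P_1,\dots,P_m$ concatenate to closed paths labelled by powers of $P_1\cdots P_m$, with exponents adding up to $|Q|$. Hence $\varphi(P_1\cdots P_m)=\sum\sigma(P_i)$. The case $m=1$ gives $\sigma(P)=\varphi(P)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Flat}]
For $k>2|u|$ the word $M=b^kuu$ does not overlap itself. Cut a reduced word $w$ between the two copies of $u$ in each occurrence of $M$, and let $\psi(w)$ be the sum of the values of $\varphi$ on the pieces. All pieces except the first and the last have the form $upu$. By Lemma \ref{Blocks}, $|\psi-\varphi|\le2$.

Consider the antisymmetrization of $\psi$, and a triple each of whose legs contains both $M$ and $M^{-1}$. In the sum of Lemma \ref{Limit}, all pieces beyond the first such occurrences cancel. The limit thus exists and is locally constant on an open set of full measure.
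\end{proof}

\section{Propagation of tameness}\label{SecProp}

From now on $U$ and $\psi_0$ are as in Theorem \ref{Dual}, and $\|\psi_0\|=1$. The hypotheses are symmetric, so everything we prove about $U$ also holds for $U^{-1}$.

\begin{proposition}\label{Prop}
For every counting class $\psi$, the cocycle $c_{U\psi}$ has an essential limit at every regular triple.
\end{proposition}

We first need configurations of points with prescribed triangles.

\begin{lemma}\label{Chain}
Let $E_1,\dots,E_M$ be $F$-invariant sets of triples of positive measure. The set of $(w_0,\dots,w_{M+1})$ such that $(w_j,w_k,w_l)\in E_k$ for all $j<k<l$ has positive measure.
\end{lemma}

\begin{proof}
Choose cylinders $(X_k,Y_k,Z_k)$ with median $1$ in which $E_k$ has density greater than $1-(M+2)^{-3}$. Construct a random geodesic from $w_0$ to $w_{M+1}$ which reads the words $X_k^{-1}Z_k$ in order, separated by $L$ uniformly chosen letters, and which continues uniformly at both ends. Let $w_k$ branch off at the $k$-th median along $Y_k$ and continue uniformly. The law of this configuration is absolutely continuous.

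Translate the $k$-th median to $1$. The law of $(w_j,w_k,w_l)$ then has a density bounded independently of $L$, since only boundedly many letters are prescribed. As $L\to\infty$ it converges on cylinder sets to the normalized measure on $(X_k,Y_k,Z_k)$. By the bound on the densities, it converges on every measurable set. For large $L$, a union bound gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop}]
Assume $\|\psi\|\le1$, and write $f=c_{U\psi}$ and $h=c_{U\psi_0}$. We take a representative of $h$ which is continuous almost everywhere. Fix a small $\kappa>0$ and put $\eta=\kappa^2$. All implied constants are absolute.

\emph{Step 1: three types of triangles.}
Since $\psi_0$ is tame and of norm one, there are independent peak tripods $A_0,A_1,A_2$ in $F'$ with the following properties. The cocycle $c_{\psi_0}$ is within $\eta$ of $-1$ on $A_0$, and within $\eta$ of $1$ on $A_1$ and $A_2$. The cocycle $c_\psi$ is constant on $A_1$, with value $s$, say.

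Put $a_i=c_{U\theta_{A_i}}$. Then $|a_0|+|a_1|+|a_2|\le1$ by Lemma \ref{Peak}. Lemma \ref{Pin} gives, almost everywhere,
\begin{align}
|h-(a_i-a_0)|&\le6(1-a_0-a_i)+\eta\qquad(i=1,2),\label{P1}\\
|h-(a_1+a_2)|&\le6(1-a_1+a_2)+\eta,\label{P2}\\
|f-sa_1|&\le6(1-a_1)+\eta.\label{P3}
\end{align}
The sets $E_i=\{a_i\ge1-\eta\}$ have positive measure. We have $h=-1+O(\eta)$ on $E_0$, and $h=1+O(\eta)$ on $E_1$ and $E_2$.

Let $N>1/\eta+1$. By Lemma \ref{Chain} there is a sequence
\[x_0,\ p_1,q_1,r_1,\ \dots,\ p_N,q_N,r_N,\ y_0\]
in which every increasing triple lies in $E_0$, $E_1$ or $E_2$, according as its middle term is a $p$, a $q$ or an $r$. By Fubini's theorem we may assume that $h$ is continuous at all these triples. We may also assume that the identities and inequalities above hold on tuples involving these points, for almost all choices of the remaining entries. Choose disjoint cones $X\ni x_0$ and $Y\ni y_0$ so small that $h$ changes by at most $\eta$ on these triples when $x_0,y_0$ are moved within $X,Y$.

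\emph{Step 2: most triangles keep their type.}
Let $u_1,\dots,u_{2N}$ be the sequence $p_1,q_1,\dots,p_N,q_N$, and let $c=a_0+a_1$. By \eqref{Cocycle}, the sum of the differences $c(x,u_k,u_{k+1})-c(x_0,u_k,u_{k+1})$ telescopes to a quantity of absolute value at most $2$. So for almost every $x\in X$, the non-negative numbers $1-c(x,u_k,u_{k+1})$ have mean $O(\eta)$. All but a fraction $O(\kappa)$ of them are at most $\kappa$.

For such an index the value of $h$ is known up to $O(\eta)$, by the choice of $X$. So \eqref{P1} determines $a_0$ and $a_1$ up to $O(\kappa)$. We argue in the same way with $y\in Y$, and with $r_m$ in place of $q_m$. For almost all $x\in X$, $y\in Y$ and all but a fraction $O(\kappa)$ of the indices $m$, we find that
\[a_0(x,p_m,q_m),\quad a_0(x,p_m,r_m),\quad a_1(p_m,q_m,y),\quad a_2(p_m,r_m,y)\]
all equal $1-O(\kappa)$. At each of these triples the other two $a_i$ are $O(\kappa)$.

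\emph{Step 3: the triangles with side $xy$.}
Fix such an index and drop it from the notation. Every cocycle $c$ satisfies
\[c(x,q,y)-c(x,r,y)=c(x,p,r)-c(x,p,q)+c(p,q,y)-c(p,r,y).\]
For $c=a_1-a_2$ the right-hand side is $2-O(\kappa)$. Since $|c|\le1$, we get $(a_1-a_2)(x,q,y)=1-O(\kappa)$. We also know that $h(x,q,y)=1+O(\eta)$. Hence \eqref{P2} gives $a_1(x,q,y)=1-O(\kappa)$, and \eqref{P3} gives
\begin{equation}\label{Edge}
f(x,q_m,y)=s+O(\kappa).
\end{equation}

\emph{Step 4: conclusion.}
Let $x,x'\in X$ and $y,z\in Y$. For small $\kappa$ some index $m$ satisfies \eqref{Edge} for all four pairs in $\{x,x'\}\times\{y,z\}$. By \eqref{Cocycle}, both $f(x,y,z)$ and $f(x',y,z)$ equal $f(q_m,y,z)+O(\kappa)$. Therefore
\[|f(x,y,z)-f(x',y,z)|=O(\kappa)\quad\text{for almost all }x,x'\in X,\ y,z\in Y.\]
Each leg of a regular triple contains the word leading from $Y$ to $X$. So for each vertex there is a translate of $(X,Y)$ in which $X$ contains that vertex and $Y$ contains the other two. Moving the three vertices in turn shows that the essential oscillation of $f$ at the triple is $O(\kappa)$. Now let $\kappa\to0$.
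\end{proof}

We write $c_{U\psi}(t)$ for the essential limit at a regular triple $t$. These functions are continuous on the set of regular triples. Identities and closed inequalities among them and counting cocycles which hold almost everywhere thus hold at all regular triples.

\section{Reconstructing the isomorphism}\label{SecRec}

\subsection{The map on triangles}
Call a triple \emph{generic} if it satisfies two conditions:
\begin{itemize}
\item its vertices are regular and lie in three distinct orbits;
\item for infinitely many $k$, it has a translate in a peak tripod with parameter $k$ whose legs have distinct suffixes of length $k+2$.
\end{itemize}
Generic triples form a comeagre set, invariant under translations and permutations. By Lemma \ref{Peak}, a generic triangle is distinguished from every other triangle by some counting cocycle.

We say that a triangle $t'$ of $F'$ \emph{represents} a regular triple $t$ of $F$ if $c_\psi(t')=c_{U\psi}(t)$ for all counting classes $\psi$.

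\begin{lemma}\label{Theta}
Outside a meagre set, every triple $t$ is generic and is represented by a unique triangle $\Theta(t)$, which is generic. The map $\Theta$ is continuous, alternating and injective on triangles, and preimages of comeagre sets are comeagre. If $\Theta'$ is the corresponding map for $U^{-1}$, then $\Theta'\Theta$ is the identity outside a meagre set.
\end{lemma}

\begin{proof}
Let $t$ be regular, and let $\psi_1,\dots,\psi_r$ be counting classes of norm at most one. Choose a translate of a peak tripod $A$ near $t$ on which each $c_{U\psi_i}$ is within $\eta$ of its value at $t$. Apply Lemma \ref{Pin} to $U^{-1}$. At almost every triple with $c_{U^{-1}\theta_A}\ge1-\eta$ we get $c_{\psi_i}=c_{U\psi_i}(t)+O(\eta)$. By compactness some triangle represents $t$.

Next let $O'$ be a dense open set of triangles of $F'$, and let $A$ be any peak tripod in $F$. By Proposition \ref{Prop}, $c_{U^{-1}\theta_A}>0.9$ almost everywhere on some non-empty open set. Choose a peak tripod $A'$ in this set whose triangles lie in $O'$. Then $\|U\theta_{A'}+\theta_A\|\ge1.9$. So there is a regular triple at which $c_{U\theta_{A'}}$ and $c_{\theta_A}$ both exceed $2/3$, and by Lemma \ref{Peak} we may take it in $A$. All triangles representing nearby regular triples lie in $\widehat{A'}$, hence in $O'$. This proves the claims about comeagre sets. Uniqueness and continuity follow because generic triangles are determined by counting cocycles.

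Finally let $t'=\Theta(t)$, let $\theta$ be a counting class on $F$ of norm at most one, and put $\alpha=c_{U^{-1}\theta}(t')$. Take a peak tripod $A'$ around $t'$ on which $c_{U^{-1}\theta}$ is within $\eta$ of $\alpha$. Since $c_{U\theta_{A'}}(t)=c_{\theta_{A'}}(t')=1$, Lemma \ref{Pin} gives $|c_\theta(t)-\alpha|\le\eta$. Thus $t$ represents $t'$ for $U^{-1}$, which proves the remaining claims.
\end{proof}

\subsection{Four-term relations}
We now show that \eqref{Cocycle} is the only way of writing a generic triangle as a sum of three others.

\begin{lemma}\label{Four}
Let $t=(x,y,z)$ be generic, and let $t_1,t_2,t_3$ be regular triangles different from $t$. Suppose that $c(t)=c(t_1)+c(t_2)+c(t_3)$ for all counting cocycles $c$. Then there is an end $w$ such that, after renumbering,
\[t_1=(w,y,z),\qquad t_2=(x,w,z),\qquad t_3=(x,y,w).\]
\end{lemma}

\begin{proof}
Take a large $k$ as in the definition of genericity for $t$. Truncate each leg of each of the four triangles after its first occurrence of $a^{\pm k}$. The truncated sides are exactly the $k$-blocks containing the median in their interior. The hypothesis says that the nine sides of the $t_j$ and the inverses of the three sides of $t$ cancel in mutually inverse pairs. No word is its own inverse.

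The \emph{type} of a truncated vertex is the suffix of length $k+2$ of its leg. It can be read from either adjacent side. The truncated vertices $\bar x,\bar y,\bar z$ of $t$ have distinct types.

Suppose that some $t_j$ has two sides of $t$ among its sides. Their types show that they are consecutive in the same order in both triangles, so the truncated triangles agree. For large $k$ this contradicts $t_j\ne t$. Thus each $t_j$ accounts for exactly one side of $t$. After renumbering and translating, the truncated triangles are
\[(w_1,\bar y,\bar z),\qquad(\bar x,w_2,\bar z),\qquad(\bar x,\bar y,w_3),\]
and the six remaining sides
\[\bar zw_1,\quad w_1\bar y,\quad\bar xw_2,\quad w_2\bar z,\quad\bar yw_3,\quad w_3\bar x\]
cancel in pairs. We claim that $w_1=w_2=w_3$.

Suppose first that some $w_j$ has the type of one of its two neighbours. By symmetry we may assume that $w_3$ has the type of $\bar x$. Comparing types, $w_3\bar x$ can only cancel $\bar xw_2$, so $w_2=w_3$. Then $\bar yw_3$ can only cancel $w_1\bar y$, so $w_1=w_3$. If no $w_j$ has the type of a neighbour, then again $\bar yw_3$ can only cancel $w_1\bar y$, and symmetrically for the other sides. This proves the claim.

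Let $d$ be the distance from the median of $t$ to the point at which the common vertex $w_j$ attaches to the truncation of $t$. One of the $t_j$ agrees with $t$ up to distance $d$ from the median. Since $t_j\ne t$, the number $d$ is bounded as $k$ varies. The translations used above therefore range over a finite set. Pass to a subsequence on which they are constant, and let $k\to\infty$.
\end{proof}

\subsection{The boundary map}
In this subsection all assertions about tuples of ends are understood outside meagre sets, and we use the Kuratowski--Ulam theorem \cite{Kechris} freely.

By \eqref{Cocycle} and Lemmas \ref{Theta} and \ref{Four}, $\Theta$ maps the four faces of a quadruple to the four faces of a quadruple. It either preserves or reverses all four orientations. The four image vertices lie in distinct $F'$-orbits.

The next step follows the idea of Whitney's reconstruction of a graph from its line graph \cite{Whitney}. Let $\tau(t)$ be the set of the three orbits of the vertices of $\Theta(t)$. For fixed $y,z$, any two of the sets $\tau(w,y,z)$ share exactly two elements. Five or more $3$-sets with this property have a pair in common. So there is a pair $P(y,z)$ contained in $\tau(w,y,z)$ for all $w$ outside a meagre set.

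The pairs $P(x,y)$, $P(y,z)$, $P(z,x)$ are the three distinct pairs in $\tau(x,y,z)$. For fixed $x$, the pairs $P(x,y)$ are thus distinct and intersect pairwise, so they have a common element $O(x)$. The map $O$ is $F$-invariant, and
\[\tau(x,y,z)=\{O(x),O(y),O(z)\}.\]
For a quadruple, the vertex opposite the image of the face omitting $x$ lies in $O(x)$.

Fix an end $x_0$ outside the exceptional set, and a point $x_0'\in O(x_0)$. The triangle $\Theta(x_0,y,z)$ has a unique translate with vertex $x_0'$. Let $f(y)$ be its vertex in $O(y)$. The quadruple $(x_0,y,z,z')$ shows that $f(y)$ does not depend on $z$. The quadruple $(x_0,x,y,z)$ then shows that
\begin{equation}\label{Vertex}
\Theta(x,y,z)=\varepsilon\cdot(f(x),f(y),f(z)),
\end{equation}
where the sign $\varepsilon$ indicates the orientation. This sign agrees on the faces of each quadruple, so it is constant. The map $f$ has analytic graph and is hence Baire measurable.

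For $\gamma\in F$ there is a unique element $\rho(\gamma,x)\in F'$ carrying $f(x)$ to $f(\gamma x)$. By \eqref{Vertex} it is the same for the three vertices of a triple, so it does not depend on $x$. We obtain a homomorphism $\rho:F\to F'$ for which $f$ is equivariant. If $\rho(\gamma)=1$, then $\Theta(\gamma x,y,z)=\Theta(x,y,z)$, so $\gamma=1$ by the injectivity of $\Theta$. An injective homomorphism between free groups of finite rank is a quasi-isometric embedding. Thus $\rho$ has a continuous injective boundary map $\partial\rho$.

\begin{lemma}\label{Bd}
We have $f=\partial\rho$ outside a meagre set.
\end{lemma}

\begin{proof}
Otherwise the median $m(x,y)\in F'$ of $f(x)$, $\partial\rho(x)$ and $\partial\rho(y)$ is defined on a non-meagre invariant set of pairs. It is Baire measurable and equivariant. One of its countably many level sets is comeagre in a non-empty open set $W$ of pairs. Some $\gamma\ne1$ has its pair of fixed points in $W$, so $\gamma W\cap W\ne\emptyset$. Then $\rho(\gamma)$ fixes a vertex of the tree, which is impossible.
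\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{Dual}]
Let $\psi$ be a counting class. By \eqref{Vertex} and Lemma \ref{Bd}, we have $c_{U\psi}=\varepsilon\,c_\psi\circ\partial\rho$ outside a meagre set. By continuity this holds at all regular triples, hence almost everywhere. Lemma \ref{Limit} identifies $c_\psi\circ\partial\rho$ with $c_{\rho^*\psi}$. So $U\psi=\varepsilon\rho^*\psi$.

Applying the same argument to $U^{-1}$ gives an injection $\rho':F'\to F$. By Lemma \ref{Theta}, the boundary map of $\rho'\rho$ takes every triple outside a meagre set to a translate of a permutation of itself. Varying $y$ and $z$ shows that it takes $x$ to a translate $g(x)x$. The element $g(x)$ is the same for the three vertices of a triple, and so it is constant. Hence $\rho'\rho$ is conjugation by this element. It follows that $\rho'$ and $\rho$ are isomorphisms.

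For uniqueness, suppose that $\varepsilon\rho^*$ is the identity on counting classes. Then $\partial\rho$ takes each generic triple to a translate of a permutation of itself. As before $\rho$ is inner, and then $\varepsilon=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
By (S1), the adjoint $U=T^*:\HH_0(F')\to\HH_0(F)$ is a bijection preserving the defect. Choose a surface $\Sigma$ with $\pi_1\Sigma=F$. By (S3), the chain $\partial\Sigma$ is flat and the rotation class ${\rm rot}$ is extremal for it. The cocycle of ${\rm rot}$ is a multiple of the orientation cocycle of the circle, restricted to the limit set $\partial F$. It is locally constant, so ${\rm rot}$ is tame.

Flatness is defined in terms of the norm alone. Hence $T(\partial\Sigma)$ is flat, and $\psi_0=U^{-1}{\rm rot}$ is extremal for it. By Proposition \ref{Flat}, $\psi_0$ is tame. Theorem \ref{Dual} now gives unique $\varepsilon$ and $[\rho]$ with $T^*=\varepsilon\rho^*$ on counting classes.

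Counting classes separate the points of $B(F')$. Indeed, write a non-zero chain in terms of cyclically reduced words which are not proper powers and are pairwise non-conjugate, even up to inversion. Counting a high power of one of these words detects its coefficient. Therefore $T=\varepsilon\rho_*$.
\end{proof}

\section{Comparison to other symmetries of quasimorphisms}\label{SecComp}

The isometric embeddings of \cite{CW} and \cite{Marchand} show that surjectivity cannot be dropped from Theorem \ref{Main}. The hypothesis on the defect cannot be dropped from Theorem \ref{Dual} either. The word replacements of \cite{HS} are bijective and exchange pairs of counting quasimorphisms, and they generate far more than $\Out(F)$. Minasyan, Sisto and Vigolo \cite{MSV} determined which automorphisms of an acylindrically hyperbolic group act trivially on its quasimorphisms. The results above concern the converse problem of recognizing the symmetries which come from automorphisms.

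We have not determined the isometry group of the completion of $B(F)$, nor that of the full space $\HH_0(F)$. Theorem \ref{Dual} leaves a dichotomy for the latter. A surjective isometry either agrees with an element of $\{\pm1\}\times\Out(F)$ on all counting classes, or sends no non-zero tame class to a tame class. We do not know whether the second alternative occurs. Finiteness of chains enters only in Section \ref{SecFlat}, where it excludes this alternative.

It would also be interesting to know whether the $\scl$ norm determines an arbitrary non-elementary torsion-free hyperbolic group. The boundary arguments of Sections \ref{SecProp} and \ref{SecRec} have natural counterparts in that setting. Section \ref{SecFlat}, however, relies on the finite combinatorics of extremal surfaces in free groups.

\begin{thebibliography}{99}

\bibitem{Bavard} C.~Bavard, Longueur stable des commutateurs, \emph{Enseign. Math.} 37 (1991), 109--150.

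\bibitem{Brooks} R.~Brooks, Some remarks on bounded cohomology, in \emph{Riemann surfaces and related topics}, Ann. of Math. Stud. 97, Princeton, 1981, 53--63.

\bibitem{BM} M.~Burger and N.~Monod, Continuous bounded cohomology and applications to rigidity theory, \emph{Geom. Funct. Anal.} 12 (2002), 219--280.

\bibitem{scl} D.~Calegari, \emph{scl}, MSJ Memoirs 20, Mathematical Society of Japan, 2009.

\bibitem{Rational} D.~Calegari, Stable commutator length is rational in free groups, \emph{J. Amer. Math. Soc.} 22 (2009), 941--961.

\bibitem{Faces} D.~Calegari, Faces of the scl norm ball, \emph{Geom. Topol.} 13 (2009), 1313--1336.

\bibitem{CW} D.~Calegari and A.~Walker, Isometric endomorphisms of free groups, \emph{New York J. Math.} 17 (2011), 713--743.

\bibitem{HS} T.~Hartnick and P.~Schweitzer, On quasioutomorphism groups of free groups and their transitivity properties, arXiv:1403.2786.

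\bibitem{Kechris} A.~S.~Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem{Marchand} A.~Marchand, Isometric embeddings of surfaces for scl, arXiv:2302.04133.

\bibitem{MM} S.~Matsumoto and S.~Morita, Bounded cohomology of certain groups of homeomorphisms, \emph{Proc. Amer. Math. Soc.} 94 (1985), 539--544.

\bibitem{MSV} A.~Minasyan, A.~Sisto and F.~Vigolo, On automorphisms, quasimorphisms, and coarse automorphisms of acylindrically hyperbolic groups, arXiv:2509.04238.

\bibitem{Royden} H.~L.~Royden, Automorphisms and isometries of Teichm\"uller space, in \emph{Advances in the theory of Riemann surfaces}, Ann. of Math. Stud. 66, Princeton, 1971, 369--383.

\bibitem{Whitney} H.~Whitney, Congruent graphs and the connectivity of graphs, \emph{Amer. J. Math.} 54 (1932), 150--168.

\end{thebibliography}
\end{document}
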